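\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newcommand{\quotedname}{}
\newtheorem*{quotedinner}{\quotedname}
\newenvironment{quoted}[1]{\renewcommand{\quotedname}{#1}\begin{quotedinner}}{\end{quotedinner}}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
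\newcommand{\one}{\mathbf{1}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{Holonomy and Hopf Algebras of Prime Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a Hopf algebra of prime dimension over an arbitrary field is commutative and cocommutative. This settles Kaplansky's eighth conjecture in positive characteristic. More generally, we show that a finite tensor category of prime Frobenius--Perron dimension is pointed, whatever the characteristic. The holonomy of a local module over a braided category gives rise to rotation operators. For almost all primes $q$, we prove that the holonomy can be removed from the part of order $q$ of such a rotation. This produces Adams operations, from which we deduce that Ostrik's $d$-number theorem holds for all finite tensor categories. As a further application, fusion categories of prime power dimension are nilpotent in every characteristic.
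\end{abstract}

\section*{Introduction}

A group of prime order is cyclic. The eighth conjecture of Kaplansky \cite{Kap} predicts a similar behavior for Hopf algebras: a Hopf algebra of prime dimension $\ell$ should be commutative and cocommutative. In characteristic zero, this was proved in \cite{Zhu}, building on \cite{Kac}. Over a field of characteristic $p>0$, the case $p>\ell$ was obtained in \cite{EG} by lifting to characteristic zero. The cases $p=2$ and $\ell<4p$ were then treated in \cite{NW}, where the remaining range is recorded as an open problem. Subsequently, the bound was improved to roughly $\ell\leq 14p/3$ in \cite{Et}, which also studies the corresponding question for finite tensor categories. To our knowledge, for every odd $p$, all but finitely many $\ell$ have remained open.

The difficulty is that the classical tools, namely the trace of the square of the antipode and the class equation, take values in the ground field. In characteristic $p$, they only determine integers modulo $p$. On the other hand, some arithmetic properties of complex fusion categories can be phrased in terms of the Grothendieck ring alone. For instance, it was shown in \cite{Os} that formal codegrees are $d$-numbers, that is algebraic integers generating a Galois-stable ideal. The proof of this fact, however, relies on semisimplicity and on characteristic zero.

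We obtain a substitute from the double braiding, which also makes a braided category a local module over itself. It was emphasized in \cite{DX} that, for a module over a braided algebra in a braided monoidal 2-category, locality is an additional structure, called a holonomy. For linear categories, this recovers the braided module categories of \cite{En,Bro,BBJ,DN}. A holonomy allows us to rotate $n$ copies of an object around an object of the module. The eigenspaces of these rotations have classes in a Grothendieck group, and so carry integral information in any characteristic.

\subsection*{Results}

We begin by showing that the two coherence equations of a holonomy pass to the associated rotations. We then prove that, over $\overline{\FF}_p$ and for almost all primes $q$, the part of order $q$ of the rotation around an object is conjugate to that of the rotation performed away from it. These two rotations come from two points of a moduli space of curves that collide in characteristic $q$, and we show that the relevant cover of this space has good reduction. Together, these facts give the following result.

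\begin{quoted}{Theorem \ref{thm:adams}}
Let $\cB$ be a finitary braided category. For all but finitely many primes $q$, there is a ring homomorphism $\psi^q:K(\cB)\to K(\cB)\otimes\ZZ[\zeta_q]$ such that $\psi^q(x)\equiv x^q$ modulo $1-\zeta_q$.
\end{quoted}

Next, let $\cC$ be a finite tensor category over an algebraically closed field, with simple objects $L_i$ and projective covers $P_i$. Its Casimir element is the class $\omega$ of $\bigoplus_i P_i\otimes{}^*L_i$ in the Grothendieck ring. Applying the previous theorem to the projective objects of the Drinfeld center, we extend the theorem of \cite{Os}.

\begin{quoted}{Theorem \ref{thm:dnumber}}
Every non-zero eigenvalue of the Casimir element of a finite tensor category is a $d$-number.
\end{quoted}

\noindent We combine this with an $\ell$-adic computation to obtain our main results.

\begin{quoted}{Theorem \ref{thm:prime}}
A finite tensor category of prime Frobenius--Perron dimension over an algebraically closed field of any characteristic is pointed.
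\end{quoted}

\begin{quoted}{Theorem \ref{thm:hopf}}
A Hopf algebra of prime dimension $\ell$ over any field is commutative and cocommutative. If the field is algebraically closed of characteristic different from $\ell$, it is the group algebra of $\ZZ/\ell$.
\end{quoted}

\noindent We also show in theorem \ref{thm:nilpotent} that fusion categories of prime power dimension are nilpotent in any characteristic. In characteristic zero, this is theorem 8.28 of \cite{ENO}, which generalizes \cite{Kac,Ma}.

Several ingredients have precedents. For quantum groups, cyclic braids were related to Adams operations in \cite{RJ}, and traces of rotations underlie the indicators of \cite{KSZ,NS}. The comparison of lifts of Frobenius with a Galois action follows \cite{BdS}. Braid group representations are studied as local systems on compactified moduli spaces in \cite{Go}; we replace the stacks used there by Kummer covers as in \cite{Hi}. Our good reduction statement is modelled on those for Hurwitz spaces \cite{Fu,Be}, and its proof is an instance of Grothendieck's two-level principle. Finally, the $\ell$-adic computation is inspired by blocks of defect one \cite{Br}.

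\section{Preliminaries}

\subsection{Finite Tensor Categories}\label{sub:ftc}

Let $\Bbbk$ be an algebraically closed field of arbitrary characteristic, and let $\cC$ be a finite tensor category over $\Bbbk$. Our conventions are those of \cite{EGNO}. In particular, ${}^*(-)$ is inverse to $(-)^*$, and
$$\Hom(V^*\otimes X,Y)\cong\Hom(X,V\otimes Y),\quad \Hom(X\otimes V,Y)\cong\Hom(X,Y\otimes V^*).$$
We write $L_0=\one,L_1,\dots,L_{r-1}$ for the simple objects, $P_i$ for their projective covers, and $J_i$ for their injective hulls. We call $\cC$ pointed if every $L_i$ is invertible. Let $G$ be the Grothendieck ring, and $K$ the Grothendieck group of projective objects. We denote the Cartan map $K\to G$ by $x\mapsto\bar{x}$, and Frobenius--Perron dimensions by $\FP$. We call $\cC$ integral if $\FP$ takes integer values on objects. The following facts can be found in \cite{EO} and in chapters 6 and 7 of \cite{EGNO}.

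\begin{enumerate}
\item[a.] Projective and injective objects coincide. The group $K$ is a $G$-bimodule, and a ring without unit with $xy=\bar{x}y=x\bar{y}$. There is an invertible object $D$ such that $\dim\Hom(\one,P)=\dim\Hom(P,D)$ for every projective $P$.
\item[b.] The element $R:=\sum_i\FP(L_i)P_i$ satisfies $aR=Ra=\FP(a)R$ for every $a$ in $G$. By definition, $\FP(\cC)=\FP(R)$.
\item[c.] If $\mathcal{D}\subseteq\cC$ is a tensor subcategory, then $\FP(\cC)/\FP(\mathcal{D})$ is an algebraic integer, which is equal to $1$ only if $\mathcal{D}=\cC$.
\item[d.] The Drinfeld center $\cZ(\cC)$ is a braided finite tensor category. The forgetful functor $F:\cZ(\cC)\to\cC$ is exact, and has a left adjoint $I$.
\end{enumerate}

We also need the class of $FI(V)=\int^X X^*\otimes V\otimes X$. This object is the image of $\int^X X\boxtimes X$ under the exact functor $\cC^{op}\boxtimes\cC\to\cC$ given by $X\boxtimes Y\mapsto X^*\otimes V\otimes Y$. Moreover, $X\boxtimes Y\mapsto\Hom(X,-)\otimes Y$ identifies $\cC^{op}\boxtimes\cC$ with the category of left exact endofunctors of $\cC$, and sends $\int^X X\boxtimes X$ to the identity (see sections 2.5 and 2.7 of \cite{Sh}). Evaluating on the objects $J_i$, we see that $\int^X X\boxtimes X$ has class $\sum_i L_i\boxtimes J_i$. Therefore, in $G$, we have
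\begin{equation}\label{eqn:FI}
FI(V)=\sum_i L_i^*\,V\,J_i.
\end{equation}

\begin{Definition}
We set $\Omega:=\sum_i P_i\,{}^*L_i\in K$, and call $\omega:=\overline{\Omega}\in G$ the Casimir element of $\cC$. Further, we define $\tau:K\to\ZZ$ by $\tau(P):=\dim\Hom(P,\one)$, and write $\nu$ for the automorphism of $G$ and $K$ induced by $(-)^{**}$.
\end{Definition}

\noindent We note that $\nu(\Omega)=\Omega$ and $\FP(\omega)=\FP(\cC)$.

\begin{Lemma}\label{lem:trace}
The pairing $G\times K\to\ZZ$ given by $(a,x)\mapsto\tau(ax)$ is perfect. Writing $\Tr(a)$ for the trace of left multiplication by $a$ on $K$, we have
$$\tau(xa)=\tau(\nu(a)x),\quad \tau(aR)=\FP(a),\quad \tau(a\Omega)=\Tr(a),\quad a\Omega=\Omega\,\nu^{-1}(a).$$
\end{Lemma}
\begin{proof}
We have $\tau(L_i^*P_j)=\dim\Hom(P_j,L_i)=\delta_{ij}$, which gives the first claim and the second formula. The first formula holds because $\tau(P\otimes V)$ and $\tau(V^{**}\otimes P)$ are both equal to $\dim\Hom(P,V^*)$. It implies that $\Tr(a)=\sum_i\tau(L_i^*aP_i)=\tau(a\Omega)$. Finally, for every $b$ in $G$, we have $\tau(ba\Omega)=\Tr(ba)=\Tr(ab)=\tau(ab\Omega)=\tau(b\Omega\nu^{-1}(a))$.
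\end{proof}

Let $\cC_{ad}$ be the full subcategory on the objects all of whose composition factors occur in a power of $\omega$. For a fusion category, this is the usual adjoint subcategory.

\begin{Lemma}\label{lem:PF}
The category $\cC_{ad}$ is a tensor subcategory of $\cC$, which is integral if $\FP(\cC)$ is an integer. If $\cC_{ad}=\cC$, then every eigenvalue of $\omega$ on $(K\otimes\CC)/\CC R$ has absolute value strictly smaller than $\FP(\cC)$.
\end{Lemma}
\begin{proof}
The matrix of right multiplication by $\omega$ on $G$ is non-negative, and has positive diagonal as $\one$ occurs in $P_0$. It has the strictly positive left and right eigenvectors $\FP$ and $\bar{R}$. By the Perron--Frobenius theorem, it is a direct sum of primitive blocks, each having $\FP(\cC)$ as a simple and strictly dominant eigenvalue. The block containing $\one$ is indexed by the simple objects of $\cC_{ad}$. If $\FP(\cC)$ is an integer, the eigenvector $\FP$ of this block is thus rational, so that $\cC_{ad}$ is integral. The last claim follows as left multiplication on $K$ is the transpose of right multiplication on $G$.

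It is clear that $\cC_{ad}$ contains $P_0$ and is closed under subquotients and tensor products. Let $L$ be a simple object of $\cC_{ad}$. As the block of $\one$ is irreducible, $\one$ occurs in $L\otimes V$ for some $V$ in $\cC_{ad}$. Since $P_0^*$ is the injective hull of $\one$, the space $\Hom(L\otimes V,P_0^*)\cong\Hom(V\otimes P_0,{}^*L)$ is non-zero. Hence ${}^*L$ lies in $\cC_{ad}$, which is therefore closed under duals.
\end{proof}

\subsection{Finitary Braided Categories}

\begin{Definition}
A finitary braided category is an additive, idempotent complete, $\Bbbk$-linear braided monoidal category $\cB$ with finite dimensional $\Hom$-spaces and finitely many indecomposable objects up to isomorphism. We write $K(\cB)$ for its split Grothendieck ring.
\end{Definition}

\begin{Example}\label{ex:projectives}
The projective objects of a braided finite tensor category form such a category once a unit is formally adjoined. Its split Grothendieck ring is $\ZZ\oplus K$.
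\end{Example}

\begin{Lemma}\label{lem:specialize}
For every finitary braided category $\cB$, there are a prime $p$ and a finitary braided category $\cB'$ over $\overline{\FF}_p$ with $K(\cB')\cong K(\cB)$.
\end{Lemma}
\begin{proof}
Represent objects as formal sums of indecomposable ones $X_i$, and pick bases of the spaces $\Hom(X_i,X_j)$ consisting of identities and radical morphisms. The composition, the tensor product of morphisms, the coherence isomorphisms, the braiding, and their inverses are described by finitely many scalars. The axioms are polynomial identities between them. These scalars generate a finitely generated ring, which admits a homomorphism to some $\overline{\FF}_p$. After applying it, the radical basis elements still span a nilpotent ideal. The $X_i$ thus remain pairwise non-isomorphic with local endomorphism rings, and their products decompose as before.
\end{proof}

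\subsection{Local Modules}

Let $\cB$ be a braided monoidal category with braiding $\beta$. We take all monoidal and module structures to be strict, and we omit identity morphisms from formulas. The following is definition 3.1.1 of \cite{DX}.

\begin{Definition}
A local $\cB$-module is a right $\cB$-module category $\mathcal{M}$ equipped with a holonomy, that is a natural automorphism $h_{M,V}$ of $M\otimes V$ such that $h_{M,\one}$ is the identity and
\begin{align}
h_{M\otimes V,W}\circ h_{M,V}&=h_{M,V\otimes W}\circ\beta_{W,V}\circ\beta_{V,W},\label{eqn:hol1}\\
h_{M\otimes V,W}&=\beta_{W,V}\circ h_{M,W}\circ\beta_{V,W}.\label{eqn:hol2}
\end{align}
\end{Definition}

\begin{Example}\label{ex:regular}
The category $\cB$ is a local module over itself with $h_{M,V}:=\beta_{V,M}\circ\beta_{M,V}$.
\end{Example}

\subsection{Covers with Good Reduction}\label{sub:covers}

Let $q$ be a prime, and let $\cO$ be the ring obtained by adjoining a primitive $q$-th root of unity to the Witt vectors of $\overline{\FF}_q$. We fix an embedding $\cO\subset\CC$, and write $\zeta_q=e^{2\pi i/q}$. By a cover, we mean a finite \'etale cover. Given a smooth projective $\cO$-scheme $Z$, we call a cover of $Z_{\CC}$ good if it is the base change of a cover of $Z$. We use the following results.

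\begin{enumerate}
\item[a.] Base change from covers of $Z$ to covers of $Z_{\CC}$ is fully faithful. For connected $Z$, it corresponds to a surjection $\pi_1(Z_{\CC})\to\pi_1(Z)$. Galois covers of degree prime to $q$ are good (expos\'e X of \cite{SGA1}).
\item[b.] A proper $\cO$-scheme and its special fiber have the same covers (ibid.).
\item[c.] Covers satisfy effective descent along finite surjective morphisms (expos\'e IX, th\'eor\`eme 4.7 of \cite{SGA1}).
\item[d.] A smooth projective variety of dimension at least $3$ has the same covers as any effective ample divisor in it (expos\'e XII, corollaire 3.5 of \cite{SGA2}).
\end{enumerate}

\begin{Lemma}\label{lem:lefschetz}
Let $Z$ be a connected smooth projective $\cO$-scheme of relative dimension at least $3$. Let $\partial=\bigcup_a\partial_a$ be a relative simple normal crossings divisor that is the support of an effective ample divisor. If a cover $Y$ of $Z_{\CC}$ is good on every $(\partial_a)_{\CC}$, then it is good.
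\end{Lemma}
\begin{proof}
Extend the restrictions of $Y$ to the schemes $\partial_a$. The double and triple intersections of the $\partial_a$ are smooth and projective over $\cO$. By a, the gluing isomorphisms provided by $Y$ extend to them and satisfy the cocycle condition. By c, we obtain a cover of $\partial$ extending $Y|_{\partial_{\CC}}$. By b and d, it is the restriction of a cover $Y'$ of $Z$. Finally, $Y'_{\CC}$ and $Y$ agree on $\partial_{\CC}$, so they are isomorphic by d.
\end{proof}

\section{Rotations and Their Properties}

\subsection{Definition}

Let us fix a local $\cB$-module $\mathcal{M}$ and an integer $n\geq 2$. We abbreviate $V^{\otimes n}$ to $V^n$.

\begin{Definition}
Given $M$ in $\mathcal{M}$ and $V$ in $\cB$, the rotation of $V$ around $M$ is the automorphism
$$\rho_{M,V}:=\beta_{V,V^{n-1}}\circ h_{M,V}$$
of $M\otimes V^n$.
\end{Definition}

Rotations satisfy an analogue of equation (\ref{eqn:hol1}). In order to state it, let $s_n:(V\otimes W)^n\to V^n\otimes W^n$ be the shuffle constructed from inverse braidings. Further, let $t_i$ denote $\beta_{W,V}\circ\beta_{V,W}$ acting on the $i$-th factor of $(V\otimes W)^n$.

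\begin{Lemma}\label{lem:composition}
The automorphisms $\rho_{M\otimes V^n,W}$ and $\rho_{M,V}$ of $M\otimes V^n\otimes W^n$ commute, and
$$\rho_{M\otimes V^n,W}\circ\rho_{M,V}\circ s_n=s_n\circ\rho_{M,V\otimes W}\circ t_1.$$
\end{Lemma}
\begin{proof}
The first claim is the naturality of $h$. Put $V':=V^{n-1}$ and $W':=W^{n-1}$. We have $s_n=\beta_{V',W}^{-1}\circ s_{n-1}$ with $s_{n-1}$ acting on the last $n-1$ factors, and $s_n=\beta_{V,W'}^{-1}\circ s_{n-1}$ with $s_{n-1}$ acting on the first $n-1$ factors. On $M\otimes V\otimes W\otimes V'\otimes W'$, we compute
\begin{align*}
\rho_{M\otimes V^n,W}\,\rho_{M,V}\,\beta_{V',W}^{-1}
&=\beta_{W,W'}\,\beta_{V,V'}\,h_{M,V}\,h_{M\otimes V\otimes V',W}\,\beta_{V',W}^{-1}\\
&=\beta_{W,W'}\,\beta_{V,V'}\,\beta_{W,V'}\,h_{M\otimes V,W}\,h_{M,V}\\
&=\beta_{V,W'}^{-1}\,\beta_{V\otimes W,V'\otimes W'}\,h_{M,V\otimes W}\,t_1.
\end{align*}
The first equality is naturality, the second uses equation (\ref{eqn:hol2}), and the third uses equation (\ref{eqn:hol1}) and the hexagon axioms. We conclude by precomposing with $s_{n-1}$ and using the naturality of $\beta$.
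\end{proof}

\begin{Corollary}\label{cor:composition}
If $e\equiv 1 \pmod n$ and $(\beta_{W,V}\circ\beta_{V,W})^e$ is the identity, then $\rho_{M,V\otimes W}^e$ is conjugate to $\rho_{M\otimes V^n,W}^e\circ\rho_{M,V}^e$.
\end{Corollary}
\begin{proof}
Write $\rho:=\rho_{M,V\otimes W}$. By lemma \ref{lem:composition}, it is enough to show that $(\rho t_1)^e$ is conjugate to $\rho^e$. The $t_i$ commute with each other, and conjugation by $\rho$ permutes them cyclically. Thus $(\rho t_1)^e=\rho^e t_1^{a_1}\cdots t_n^{a_n}$ with $\sum_i a_i=e$. As $e\equiv 1\pmod n$, conjugating such an expression by $t_i^{\pm1}$ transfers one unit between two cyclically adjacent exponents. It is therefore conjugate to $\rho^et_1^e=\rho^e$.
\end{proof}

\subsection{Good Reduction of the Braid Covers}\label{sub:good}

In this section and the next, $\cB$ is a finitary braided category over $\overline{\FF}_p$. We write $B_n$ for the braid group, $PB_n$ for the pure braid group, and $\Delta^2$ for the full twist. Let $\Theta_n$ be the group of pure braids that act trivially on $X_1\otimes\cdots\otimes X_n$ for all objects $X_i$. It is normal in $B_n$. By naturality, it is enough to test this condition when every $X_i$ is the sum of the indecomposable objects. As finitely generated matrix groups over $\overline{\FF}_p$ are finite, $\Theta_n$ has finite index. We set
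$$N:=p\cdot[PB_4:\Theta_4],$$
and record three properties.

\begin{enumerate}
\item[i.] For $n\leq4$, the index $[PB_n:\Theta_n]$ divides $N$, as we may take some of the $X_i$ to be $\one$.
\item[ii.] The $N$-th power of the full twist on any set of adjacent strands lies in $\Theta_n$. Namely, such a twist acts as a product of commuting double braidings, whose orders divide $N$ by i.
\item[iii.] Replacing one strand of a braid in $\Theta_m$ by a braid in $\Theta_s$ gives a braid in $\Theta_{m+s-1}$.
\end{enumerate}

Let $M_n$ be the space of $n$ distinct points $x_i$ of the affine line modulo affine transformations, so that $\pi_1(M_n(\CC))=PB_n/\langle\Delta^2\rangle$. Let $\Mbar_n:=\Mbar_{0,n+1}$ be its compactification by stable curves. We recall from \cite{Kn,GHP} that $\Mbar_n$ is smooth and projective over $\ZZ$ of relative dimension $n-2$. Forgetting points extends to the compactifications, and $\Mbar_{n+1}\to\Mbar_n$ is the universal curve. The boundary is a relative simple normal crossings divisor. It has one component $D_S$ for each proper subset $S$ of the indices with $|S|\geq2$, along which the points indexed by $S$ collide. Near any of its points, $D_S$ has a local equation that is one of the ratios $(x_i-x_j)/(x_a-x_b)$. Finally, the cross-ratios embed $\Mbar_n$ into a product of projective lines, and the boundary is the locus where one of them is $0$, $1$, or $\infty$. In particular, it is the support of an effective ample divisor.

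We now fix a prime $q$ that does not divide $N$, and work over the ring $\cO$ of section \ref{sub:covers}. Let $\cX_n$ be the normalization of $\Mbar_n$ in the field obtained by adjoining the $N$-th roots of all the above ratios. Every ratio is locally a unit times a monomial in the local equations $u_a$ of the boundary, which are themselves ratios. Hence, \'etale locally, $\cX_n$ is a disjoint union of copies of $\{y_a^N=u_a\}$. It follows that $\cX_n$ is smooth and projective over $\cO$. Moreover, the reduced preimage $\partial$ of the boundary is a relative simple normal crossings divisor, and is the support of an effective ample divisor.

Let $\Lambda_n\subset PB_n$ be the group of braids all of whose linking numbers are divisible by $N$. The complement of $\partial$ in $\cX_n(\CC)$ is connected with fundamental group $\Lambda_n/\langle\Delta^{2N}\rangle$. The meridians of $\partial$ are conjugates of $N$-th powers of full twists on adjacent strands, so they lie in $\Theta_n$ by ii. We therefore obtain a connected Galois cover $Y_n$ of $(\cX_n)_{\CC}$ with group $\Lambda_n/(\Lambda_n\cap\Theta_n)$.

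\begin{Proposition}\label{prop:good}
The cover $Y_n$ is good for every $n\geq2$.
\end{Proposition}
\begin{proof}
For $n\leq4$, its degree is prime to $q$ by i. Let $n\geq5$. We argue by induction. By lemma \ref{lem:lefschetz}, it is enough to show that $Y_n$ is good on each component $\partial_a$ of $\partial$. Say that $\partial_a$ lies over $D_S$, and let $T$ consist of one element of $S$ together with the complement of $S$. We have $2\leq|S|,|T|<n$. The two forgetful morphisms $\Mbar_n\to\Mbar_{|S|}$ and $\Mbar_n\to\Mbar_{|T|}$ pull ratios back to ratios. They therefore lift to morphisms of $\cO$-schemes $\cX_n\to\cX_{|S|}$ and $\cX_n\to\cX_{|T|}$, which act on fundamental groups by deleting strands.

As $\Lambda_n$ and $\Theta_n$ are normal in $B_n$, we are free to choose the base point near $\partial_a$, with the points indexed by $S$ adjacent. A loop in $\partial_a(\CC)$ can be pushed off $\partial$ to a loop along which these points stay in a small disc containing none of the others. It is thus represented by an element $\gamma$ of $\Lambda_n$ that is obtained by replacing a strand of a pure braid $\gamma_T$ by a pure braid $\gamma_S$. The braids $\gamma_S$ and $\gamma_T$ are the images of $\gamma$ under the two deletions. If they lie in $\Theta_{|S|}$ and $\Theta_{|T|}$, then $\gamma$ lies in $\Theta_n$ by iii.

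This shows that, on $(\partial_a)_{\CC}$, every loop that acts trivially on the pullbacks of $Y_{|S|}$ and $Y_{|T|}$ acts trivially on $Y_n$. These two pullbacks are good by induction. Hence the action on $Y_n$ factors through $\pi_1(\partial_a)$, as desired.
\end{proof}

\subsection{Removing the Holonomy}

We keep the prime $q\nmid N$, and consider rotations with $n=q$ in the local module of example \ref{ex:regular}. We fix an integer $e$ with $e\equiv0\pmod N$ and $e\equiv1\pmod q$.

\begin{Proposition}\label{prop:removal}
For all objects $M$ and $V$ of $\cB$, the automorphism $\rho_{M,V}^e$ of $M\otimes V^q$ has order dividing $q$, and is conjugate to $\mathrm{Id}_M\otimes\rho_{\one,V}^e$.
\end{Proposition}
\begin{proof}
We use $q+1$ points $x_0,\dots,x_q$, and drop the subscript $q+1$ from $PB$, $\Theta$, $\Lambda$, $\Mbar$, $\cX$, and $Y$. The group $B'\subset B_{q+1}$ of braids whose permutation fixes $0$ acts on $M\otimes V^q$. The automorphisms $\rho_{M,V}$ and $\mathrm{Id}_M\otimes\rho_{\one,V}$ are the images of
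$$a_1:=\sigma_{q-1}\cdots\sigma_1\sigma_0^2\quad\text{and}\quad a_2:=\sigma_{q-1}\cdots\sigma_1.$$
Place $x_1,\dots,x_q$ at the $q$-th roots of unity, and rotate them by the angle $2\pi/q$. Up to conjugation in $B'$, this motion gives the braid $a_1$ if $x_0=0$, and the braid $a_2$ if $x_0$ is far away. We replace $a_1$ and $a_2$ by these conjugates, which have the same permutation $\pi$. We have $a_1^q=\Delta^2$, and $a_2^q$ is a conjugate of the full twist on $q$ strands. Thus $a_1^{eq}$ and $a_2^{eq}$ lie in $\Lambda\cap\Theta$, which proves the first claim.

Put $\Pi:=(\Lambda\cap\Theta)\langle\Delta^2\rangle$. Over the interior of $\Mbar$, the variety $Y$ is the cover associated to $\Pi$. As $\Pi$ is normal in $B_{q+1}$, the finite group $\Gamma:=B_{q+1}/\Pi$ acts on $Y$, compatibly with the action of the symmetric group on $\Mbar$. The induced action on $\cX_{\CC}$ permutes the $N$-th roots of the ratios up to roots of unity in $\cO$, so it extends to $\cX$. By proposition \ref{prop:good}, $Y$ extends to a Galois cover $\cY$ of $\cX$, and the action of $\Gamma$ extends to $\cY$ by full faithfulness. We note that $\cY$ is the normalization of $\Mbar$ in a Galois extension with group $PB/\Pi$. This group is therefore transitive on the geometric fibers of $\cY\to\Mbar$.

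Firstly, we exhibit fixed points. Let $z_1$ and $z_2$ be the points of $\Mbar$ given by $x_j=\zeta_q^{j-1}$ for $1\leq j\leq q$, together with $x_0=0$ and $x_0\to\infty$ respectively. The motion defining $a_1$ projects to the constant path at $z_1$. Thus, a conjugate of $a_1$ by a pure braid fixes a point $y_1$ of $Y$ over $z_1$. The motion defining $a_2$ projects to a path in an arbitrarily small neighborhood of $z_2$, whose lifts each stay near a single point over $z_2$. Thus, a conjugate of $a_2$ by a pure braid fixes a point $y_2$ over $z_2$.

Secondly, we claim that $z_1$ and $z_2$ have the same reduction in characteristic $q$. Apply the affine transformation $x\mapsto(x-1)/(\zeta_q-1)$. For $j\geq1$, the point $x_j$ becomes an element of $\cO$ that reduces to $j-1$. These $q$ points thus define an $\cO$-point of $M_q$, over which the universal curve is the projective line over $\cO$ with coordinate $x_0$. On this line, $z_1$ and $z_2$ are the points $1/(1-\zeta_q)$ and $\infty$. Both reduce to $\infty$, which proves the claim.

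The points $y_1$ and $y_2$ are defined over a finite extension of the fraction field of $\cO$, and specialize to points of the same fiber of $\cY\to\Mbar$. After conjugating by pure braids, we may therefore assume that $a_1$ and $a_2$ fix the same point $\bar{y}$ of $\cY(\overline{\FF}_q)$. Let $\Sigma$ be the group of elements of $\Gamma$ that fix $\bar{y}$ and whose permutation is a power of $\pi$. As $\cY\to\cX$ is \'etale, its Galois group $\Lambda\Pi/\Pi$ acts freely. The kernel of $\Sigma\to\langle\pi\rangle$ thus embeds into $PB/\Lambda\Pi$, which is killed by $N$. Hence the Sylow $q$-subgroups of $\Sigma$ have order $q$. The elements $a_1^e$ and $a_2^e$ of $\Sigma$ have order $q$ and both map to $\pi$. By Sylow's theorem, they are conjugate in $\Sigma$.

Finally, we have found $\gamma$ in $B'$ and an integer $j$ such that $\gamma a_1^e\gamma^{-1}\equiv a_2^e\Delta^{2j}$ modulo $\Theta$. Taking $q$-th powers gives $\Delta^{2jq}\in\Theta$. As $\Delta^{2N}\in\Theta$ and $q\nmid N$, we get $\Delta^{2j}\in\Theta$. The action of $\gamma$ on $M\otimes V^q$ provides the desired conjugation.
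\end{proof}

\subsection{Adams Operations}

\begin{Theorem}\label{thm:adams}
Let $\cB$ be a finitary braided category. For all but finitely many primes $q$, there is a ring homomorphism $\psi^q:K(\cB)\to K(\cB)\otimes\ZZ[\zeta_q]$ such that $\psi^q(x)\equiv x^q$ modulo $1-\zeta_q$.
\end{Theorem}
\begin{proof}
By lemma \ref{lem:specialize}, we may assume that the ground field is $\overline{\FF}_p$. Let $q\nmid N$ and $e$ be as above. As $q\neq p$, we may identify the groups of $q$-th roots of unity in $\overline{\FF}_p$ and in $\CC$. An automorphism $g$ of an object $X$ with $g^q=1$ has eigenobjects $X_\lambda$, and we put $[g]:=\sum_\lambda\lambda[X_\lambda]$. This element is invariant under conjugation, and is congruent to $[X]$ modulo $1-\zeta_q$. We define
$$\psi^q(V):=[\rho_{\one,V}^e].$$

The rotation of $V\oplus W$ permutes the $2^q$ summands of $(V\oplus W)^q$ by shifting their indices cyclically, and so does its $e$-th power. Apart from $V^q$ and $W^q$, the summands lie in free orbits. On such an orbit all eigenobjects are isomorphic, so it contributes zero. Thus $\psi^q$ is additive. The congruence holds on objects, and hence everywhere as $K(\cB)$ is commutative.

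It remains to prove multiplicativity. Let $X_\lambda$ be the eigenobjects of $\rho_{\one,V}^e$ on $V^q$. By naturality, $\rho_{V^q,W}^e$ restricts to $\rho_{X_\lambda,W}^e$ on $X_\lambda\otimes W^q$. Using corollary \ref{cor:composition}, and then proposition \ref{prop:removal}, we find
$$\psi^q(V\otimes W)=\sum_\lambda\lambda\,[\rho_{X_\lambda,W}^e]=\sum_\lambda\lambda\,[X_\lambda]\,\psi^q(W)=\psi^q(V)\,\psi^q(W).\qedhere$$
\end{proof}

\begin{Corollary}\label{cor:idempotents}
Let $\epsilon=\sum_i c_i[X_i]$ be an idempotent of $K(\cB)\otimes\overline{\QQ}$, written in the basis of indecomposable objects. Then the fractional ideal generated by the $c_i$ is stable under $\mathrm{Gal}(\overline{\QQ}/\QQ)$.
\end{Corollary}
\begin{proof}
The finite dimensional commutative algebra $K(\cB)\otimes\overline{\QQ}$ has finitely many idempotents. Let $\mathbb{L}$ be a Galois number field containing all of their coefficients, and let $g$ be in $\mathrm{Gal}(\mathbb{L}/\QQ)$. By Chebotarev's theorem, $g$ is the Frobenius element at primes $\mathfrak{q}$ lying over arbitrarily large primes $q$. We take $q$ so large that $\psi^q$ exists, and that the idempotents are integral at $\mathfrak{q}$ and pairwise distinct modulo $\mathfrak{q}$. Extend $\psi^q$ linearly, and pick a prime of $\mathbb{L}(\zeta_q)$ over $\mathfrak{q}$. Modulo this prime, we have
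$$\psi^q(g\epsilon)=\sum_i g(c_i)\,\psi^q(X_i)\equiv\sum_i c_i^q\,[X_i]^q\equiv\epsilon^q=\epsilon.$$
As $\psi^q(g\epsilon)$ is an idempotent, it is equal to $\epsilon$. Every $c_i$ is thus a $\ZZ[\zeta_q]$-linear combination of the $g(c_j)$. The ideal $\mathfrak{a}$ generated by the $c_i$ therefore satisfies $\mathfrak{a}\subseteq g\mathfrak{a}$. Equality follows as $g$ has finite order.
\end{proof}

\section{Applications and Examples}

\subsection{Formal Codegrees}

We return to a finite tensor category $\cC$ over $\Bbbk$, with the notation of section \ref{sub:ftc}. Following \cite{Os}, an algebraic integer is a $d$-number if the ideal that it generates in the ring of all algebraic integers is Galois-stable.

\begin{Example}
If $\cC$ is a fusion category, then $\omega$ acts on an irreducible representation $E$ of $G$ by $\dim E$ times the formal codegree of $E$. If $\cC$ is the category of representations of a finite group in characteristic $p$, then the eigenvalues of $\omega$ are the orders of the centralizers of the $p$-regular elements.
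\end{Example}

\begin{Theorem}\label{thm:dnumber}
Every non-zero eigenvalue of the Casimir element of a finite tensor category is a $d$-number.
\end{Theorem}
\begin{proof}
Throughout the proof, we extend scalars in $G$ and $K$ to $\overline{\QQ}$.

Firstly, we describe the part of $G$ on which $\omega$ is invertible. Let $m$ be the order of $\nu$. By lemma \ref{lem:trace}, we have $a\omega=\omega\nu^{-1}(a)$, so that $\omega^m$ is central. There is thus a $\nu$-invariant central idempotent $\epsilon$ such that $\omega$ is invertible in $\epsilon G$ and nilpotent in $(1-\epsilon)G$. If $b$ is in the radical of $G$, then $\tau(ab\Omega)=\Tr(ab)=0$ for all $a$, so that $b\Omega=0$. Hence $\epsilon G$ is semisimple. Every non-zero eigenvalue of $\omega$ occurs in one of its simple factors $\epsilon_EG=\End(E)$, which we now fix.

As $\nu^{-1}$ acts on $\epsilon G$ as conjugation by $\omega$, it fixes $\epsilon_E$. By lemma \ref{lem:trace}, $\epsilon_E$ therefore commutes with $K$, and $\epsilon_EK$ is dual to $\End(E)$. The Cartan map $\epsilon_EK\to\End(E)$ is a map of bimodules whose image contains the invertible element $\epsilon_E\omega$. It is thus an isomorphism, which we use to identify the two spaces. Set $\kappa:=\epsilon_E\omega/\dim E$. For $a$ in $\End(E)$, we have $\tau(a\Omega)=\Tr(a)=\dim E\cdot\tr(a)$. It follows that
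$$\tau(x)=\tr(x\kappa^{-1})\quad\text{for all }x\in\epsilon_EK.$$

Secondly, we compute $FI(x)$ for $x$ in $\epsilon_EK$. Put $\tau'(P):=\dim\Hom(\one,P)$. Then $\tau'(x)=\tau(D^{-1}x)=\tr(x(D\kappa)^{-1})$. Moreover, $\tau'(J_iL_j^*)=\dim\Hom(L_j,J_i)=\delta_{ij}$, so the $L_i^*$ and the $J_i$ are dual bases for the pairing $(y,a)\mapsto\tau'(ya)$. In terms of matrix units $e_{jk}$, the component of $\sum_iL_i^*\otimes J_i$ in $\End(E)\otimes\End(E)$ is therefore $\sum_{j,k}e_{jk}\otimes D\kappa e_{kj}$. By equation (\ref{eqn:FI}), $FI(x)$ acts on $E$ as
\begin{equation}\label{eqn:scalar}
\sum_{j,k}e_{jk}\,x\,D\kappa\,e_{kj}=\tr(xD\kappa)\,\mathrm{Id}_E.
\end{equation}

Thirdly, we pass to the center. Let $X_j$ be the simple objects of $\cZ(\cC)$, let $Q_j$ be their projective covers, and let $\tau_{\cZ}$ be the analogue of $\tau$. For $X$ in $\cZ(\cC)$, the class of $F(X)$ is central in $G$, and so acts on $E$ by a scalar $\chi(X)$. This defines a character $\chi$ of the Grothendieck ring of $\cZ(\cC)$, whose values on objects are algebraic integers. Put
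$$R_\chi:=\sum_j\chi(X_j^*)\,Q_j,\qquad f:=\chi(\bar{R}_\chi).$$
The element $R_\chi$ is characterized by $\tau_{\cZ}(XR_\chi)=\chi(X)$ for all $X$. Hence $XR_\chi=\chi(X)R_\chi$, and $R_\chi^2=fR_\chi$.

The functor $I$ preserves projective objects, as it is left adjoint to an exact functor. For $x$ in $\epsilon_EK$, adjunction gives $\tau_{\cZ}(X\,I(x))=\tau(F(X)x)=\chi(X)\tau(x)$. Thus $I(x)=\tau(x)R_\chi$, so that $FI(x)$ acts on $E$ by the scalar $f\tr(x\kappa^{-1})$. Comparing with equation (\ref{eqn:scalar}), we get $f\kappa^{-1}=D\kappa$, that is
$$\kappa^2=fD^{-1}.$$
In particular, $f$ is non-zero.

Finally, $R_\chi/f$ is an idempotent in the split Grothendieck ring of the finitary braided category that example \ref{ex:projectives} associates to $\cZ(\cC)$. The coefficients of $R_\chi$ are algebraic integers, and one of them is $\chi(\one)=1$. Those of $R_\chi/f$ therefore generate the ideal $(1/f)$. By corollary \ref{cor:idempotents}, $f$ is a $d$-number. As $D$ has finite order in $G$, the square of an eigenvalue of $\omega$ on $E$ is $(\dim E)^2f$ times a root of unity. Such an eigenvalue is thus a $d$-number.
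\end{proof}

\subsection{Prime Power Dimension}

Let $\ell$ be a prime, which may be equal to the characteristic of $\Bbbk$. We fix an embedding of $\overline{\QQ}$ into $\overline{\QQ}_\ell$, and write $v$ for the valuation with $v(\ell)=1$.

\begin{Proposition}\label{prop:criterion}
Assume that $\FP(\cC)=\ell^n$ and that $\cC_{ad}=\cC$. Then $\cC$ is integral, and every non-zero eigenvalue $\lambda$ of $\omega$ on $K/\ZZ R$ satisfies $v(\lambda)<n$.
\end{Proposition}
\begin{proof}
Integrality follows from lemma \ref{lem:PF}. Suppose that $v(\lambda)\geq n$. By theorem \ref{thm:dnumber}, the same holds for all the conjugates of $\lambda$. Thus $\lambda/\ell^n$ is a non-zero algebraic integer, and some conjugate of $\lambda$ has absolute value at least $\ell^n$. This conjugate is again an eigenvalue of $\omega$ on $K/\ZZ R$, which contradicts lemma \ref{lem:PF}.
\end{proof}

Recall from \cite{GN} that a fusion category is nilpotent if its iterated adjoint subcategories reach $\mathbf{Vect}$. We stress that we make no assumption on the global dimension.

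\begin{Theorem}\label{thm:nilpotent}
A fusion category of Frobenius--Perron dimension $\ell^n$ over an algebraically closed field of any characteristic is nilpotent.
\end{Theorem}
\begin{proof}
Let $n\geq1$. We have $K=G$, and the matrix of $\omega=\sum_iL_i\,{}^*L_i$ is positive definite. Lemma \ref{lem:trace} gives $\Tr(\omega^{-1})=\tau(\one)=1$. The inverses of the eigenvalues of $\omega$ on $(K\otimes\CC)/\CC R$ thus add up to $1-\ell^{-n}$, so that one of these eigenvalues has valuation at least $n$. By proposition \ref{prop:criterion}, we have $\cC_{ad}\neq\cC$. Now, $\FP(\cC_{ad})$ is an integer by lemma \ref{lem:PF}, and so is a proper divisor of $\ell^n$. We conclude by induction.
\end{proof}

\begin{Remark}
Without semisimplicity, $\omega$ need not be invertible, and we may have $\cC_{ad}=\cC$. This happens for the small quantum group of $\mathfrak{sl}_2$ of dimension $\ell^3$, with $\ell$ odd. The point of the next section is that, in prime dimension, a suitable non-zero eigenvalue can always be found.
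\end{Remark}

\subsection{Prime Dimension}

\begin{Theorem}\label{thm:prime}
A finite tensor category of prime Frobenius--Perron dimension over an algebraically closed field of any characteristic is pointed.
\end{Theorem}
\begin{proof}
Suppose that $\FP(\cC)=\ell$ and that $\cC$ is not pointed. By lemma \ref{lem:PF}, $\FP(\cC_{ad})$ is an integer, and so is equal to $1$ or $\ell$. In the first case, we would have $P_0=\one$, so that $\cC$ would be semisimple, with every $L_i\otimes{}^*L_i$ a multiple of $\one$. This is impossible as $\cC$ is not pointed. Thus $\cC_{ad}=\cC$, and $\cC$ is integral. The sum $\ell=\sum_i\FP(L_i)\FP(P_i)$ has $r\geq2$ terms, one of which is larger than $1$. Therefore,
$$r<\ell\quad\text{and}\quad\FP(P_0)<\ell.$$
We will contradict proposition \ref{prop:criterion} by finding an eigenvalue of valuation $1$. From now on, we extend scalars in $G$ and $K$ to $\ZZ_\ell$.

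Let $\mathfrak{J}$ be the Jacobson radical of $G$. The reduction of $\FP$ modulo $\ell$ is the projection of the semisimple ring $G/\mathfrak{J}$ onto a factor $\FF_\ell$. The identity of this factor is $\nu$-invariant. As $\nu$ permutes the $r<\ell$ simple objects, its order is prime to $\ell$. By averaging, we can lift this identity to a $\nu$-invariant element $b$ of $G$. Then $\epsilon:=\lim_m b^{m!}$ is a $\nu$-invariant idempotent with $\FP(\epsilon)=1$. The ring $\epsilon G\epsilon$ is local, and its units are the elements $a$ with $\FP(a)\not\equiv0\pmod\ell$. Further, we have $\epsilon\Omega=\Omega\epsilon$ by lemma \ref{lem:trace}, and $\epsilon R=R\epsilon=R$.

Let $n$ be the rank of $\epsilon K$. The coefficient of $P_0$ in $R$ is $1$, so $\ZZ_\ell R$ is a direct summand of $\epsilon K$. If we had $n=1$, then $\epsilon P_0$ would be a multiple of $R$, and $\ell$ would divide $\FP(P_0)$. Thus $1<n\leq r<\ell$.

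For $a$ in $G$, the element $\epsilon a\epsilon-\FP(a)\epsilon$ lies in the maximal ideal of $\epsilon G\epsilon$, and so acts nilpotently on $\epsilon K/\ell\epsilon K$. Using lemma \ref{lem:trace}, we get
$$\tau(a\epsilon\Omega)=\Tr(\epsilon a\epsilon)\equiv n\FP(a)=\tau(a\,nR)\pmod\ell.$$
As the pairing is perfect, there is an element $y$ of $K$ such that
$$\epsilon\Omega=nR+\ell y,$$
and we necessarily have $y=\epsilon y\epsilon$. Applying $\FP$ gives $\ell=n\ell+\ell\FP(y)$, so that $\FP(y)=1-n$. This is not divisible by $\ell$. Hence $\bar{y}$ is a unit of $\epsilon G\epsilon$.

Finally, we have $\bar{R}x=\FP(x)R$ for every $x$ in $K$. It follows that $\omega$ acts as $\ell\bar{y}$ on the non-zero free module $\epsilon K/\ZZ_\ell R$, on which $\bar{y}$ is invertible. Thus $\omega$ has an eigenvalue of valuation exactly $1$ on $K/\ZZ_\ell R$. This is the desired contradiction.
\end{proof}

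\begin{Remark}
As recalled in section 7 of \cite{Et}, a pointed finite tensor category of prime dimension $\ell$ is of one of two kinds. Either it is the category of $\ZZ/\ell$-graded vector spaces with associator given by a 3-cocycle, or its only simple object is $\one$ and $\Bbbk$ has characteristic $\ell$.
\end{Remark}

\begin{Theorem}\label{thm:hopf}
A Hopf algebra of prime dimension $\ell$ over any field is commutative and cocommutative. If the field is algebraically closed of characteristic different from $\ell$, it is the group algebra of $\ZZ/\ell$.
\end{Theorem}
\begin{proof}
We may assume that the field is algebraically closed. The category of finite dimensional modules over the Hopf algebra $H$ has Frobenius--Perron dimension $\ell$. By theorem \ref{thm:prime}, every simple $H$-module has dimension one, that is $H^*$ is pointed. By \cite{NZ}, the dimension of a Hopf subalgebra of $H^*$ divides $\ell$. If $H^*$ has a non-trivial grouplike element, it is therefore the group algebra of $\ZZ/\ell$. In characteristic different from $\ell$, this Hopf algebra is self-dual.

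Otherwise, $H^*$ is connected, and so contains a non-zero primitive element. This element generates a commutative and cocommutative Hopf subalgebra, which must be all of $H^*$. Its minimal polynomial is then an additive polynomial of degree $\ell$, so that the field has characteristic $\ell$.
\end{proof}

\begin{thebibliography}{EGNO}

\bibitem[BBJ]{BBJ} D.~Ben-Zvi, A.~Brochier, and D.~Jordan, Quantum character varieties and braided module categories, \emph{Selecta Math.} 24 (2018).

\bibitem[BdS]{BdS} J.~Borger and B.~de Smit, Galois theory and integral models of $\Lambda$-rings, \emph{Bull. London Math. Soc.} 40 (2008).

\bibitem[Be]{Be} S.~Beckmann, Ramified primes in the field of moduli of branched coverings of curves, \emph{J. Algebra} 125 (1989).

\bibitem[Br]{Br} R.~Brauer, Investigations on group characters, \emph{Ann. of Math.} 42 (1941).

\bibitem[Bro]{Bro} A.~Brochier, Cyclotomic associators and finite type invariants for tangles in the solid torus, \emph{Algebr. Geom. Topol.} 13 (2013).

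\bibitem[DN]{DN} A.~Davydov and D.~Nikshych, Braided Picard groups and graded extensions of braided tensor categories, \emph{Selecta Math.} 27 (2021).

\bibitem[DX]{DX} T.~D.~D\'ecoppet and H.~Xu, Local modules in braided monoidal 2-categories, arXiv:2307.02843.

\bibitem[EG]{EG} P.~Etingof and S.~Gelaki, On finite-dimensional semisimple and cosemisimple Hopf algebras in positive characteristic, \emph{Int. Math. Res. Not.} (1998).

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik, \emph{Tensor Categories}, Math. Surveys Monogr. 205, AMS, 2015.

\bibitem[En]{En} B.~Enriquez, Quasi-reflection algebras and cyclotomic associators, \emph{Selecta Math.} 13 (2007).

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych, and V.~Ostrik, On fusion categories, \emph{Ann. of Math.} 162 (2005).

\bibitem[EO]{EO} P.~Etingof and V.~Ostrik, Finite tensor categories, \emph{Mosc. Math. J.} 4 (2004).

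\bibitem[Et]{Et} P.~Etingof, Frobenius--Perron dimensions of integral $\ZZ_+$-rings and applications, arXiv:1812.06556.

\bibitem[Fu]{Fu} W.~Fulton, Hurwitz schemes and irreducibility of moduli of algebraic curves, \emph{Ann. of Math.} 90 (1969).

\bibitem[GHP]{GHP} L.~Gerritzen, F.~Herrlich, and M.~van der Put, Stable $n$-pointed trees of projective lines, \emph{Indag. Math.} 50 (1988).

\bibitem[GN]{GN} S.~Gelaki and D.~Nikshych, Nilpotent fusion categories, \emph{Adv. Math.} 217 (2008).

\bibitem[Go]{Go} P.~Godfard, Hodge structures on conformal blocks, arXiv:2406.07459.

\bibitem[Hi]{Hi} F.~Hirzebruch, Arrangements of lines and algebraic surfaces, in \emph{Arithmetic and Geometry II}, Birkh\"auser, 1983.

\bibitem[Kac]{Kac} G.~I.~Kac, Certain arithmetic properties of ring groups, \emph{Funct. Anal. Appl.} 6 (1972).

\bibitem[Kap]{Kap} I.~Kaplansky, \emph{Bialgebras}, Lecture Notes, University of Chicago, 1975.

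\bibitem[Kn]{Kn} F.~Knudsen, The projectivity of the moduli space of stable curves, II and III, \emph{Math. Scand.} 52 (1983).

\bibitem[KSZ]{KSZ} Y.~Kashina, Y.~Sommerh\"auser, and Y.~Zhu, On higher Frobenius--Schur indicators, \emph{Mem. Amer. Math. Soc.} 181 (2006).

\bibitem[Ma]{Ma} A.~Masuoka, The $p^n$ theorem for semisimple Hopf algebras, \emph{Proc. Amer. Math. Soc.} 124 (1996).

\bibitem[NS]{NS} S.-H.~Ng and P.~Schauenburg, Congruence subgroups and generalized Frobenius--Schur indicators, \emph{Comm. Math. Phys.} 300 (2010).

\bibitem[NW]{NW} S.-H.~Ng and X.~Wang, Hopf algebras of prime dimension in positive characteristic, \emph{Bull. London Math. Soc.} 51 (2019).

\bibitem[NZ]{NZ} W.~D.~Nichols and M.~B.~Zoeller, A Hopf algebra freeness theorem, \emph{Amer. J. Math.} 111 (1989).

\bibitem[Os]{Os} V.~Ostrik, On formal codegrees of fusion categories, \emph{Math. Res. Lett.} 16 (2009).

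\bibitem[RJ]{RJ} M.~Rosso and V.~Jones, On the invariants of torus knots derived from quantum groups, \emph{J. Knot Theory Ramifications} 2 (1993).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Sh]{Sh} K.~Shimizu, Non-degeneracy conditions for braided finite tensor categories, arXiv:1602.06534.

\bibitem[Zhu]{Zhu} Y.~Zhu, Hopf algebras of prime dimension, \emph{Int. Math. Res. Not.} (1994).

\end{thebibliography}

\end{document}
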